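# Poisson summation on the Steinberg–Hitchin base of GL(n) and the isolation of the residual spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frenkel, Langlands and Ngô proposed to remove the nontempered spectrum from the trace formula by Poisson summation over characteristic polynomials. This has been done for GL(2) and GL(3), where all residual representations are one-dimensional. We treat GL(n) for every n, over every number field, with arbitrary ramification. Iterating the Poisson summation produces one geometric term for each partition λ of n. We prove that this term is a Kuznetsov-type distribution on the group dual to the centralizer of the Arthur SL₂ of type λ. Each Speh representation occurs, with coefficient exactly one, as a residue of the term of its own type. After the terms with λ ≠ (1ⁿ) are subtracted, what remains is the cuspidal trace and a contribution of Eisenstein series induced from cusp forms.

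## 1. Introduction

### 1.1. The problem and earlier work

Beyond Endoscopy inserts $L$-functions $L^S(z,\pi,r)$ into the trace formula and looks for poles at $z=1$. Wong [Wo] constructs such a weighted formula for $\operatorname{Re}z$ large. It contains the representations with nontrivial Arthur $\mathrm{SL}_2$, whose $L$-functions can have poles to the right of $z=1$.

Frenkel, Langlands and Ngô [FLN] proposed to remove these representations on the geometric side, by Poisson summation on the Steinberg–Hitchin base. They expected each $\mathrm{SL}_2$ to be accounted for by trace formulas of smaller groups. Wong avoids this route for two reasons. The Poisson summation was unavailable in higher rank, and it was unclear how to match the dual sum with the nontempered spectrum. This paper addresses both points for $\mathrm{GL}_n$.

The best previous results that I know are these.

* [FLN] shows for general groups that the zero frequency gives the one-dimensional representations, if Poisson summation is granted.
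* Altuğ [Al] justified a Poisson summation for $\mathrm{GL}_2/\mathbb Q$ and isolated the trivial representation. See [EEKW] and [Ch] for other fields and for ramification.
* Deng and Espinosa [DE] did the same for $\mathrm{GL}_3/\mathbb Q$, with spherical test functions at the finite places.
* For $n\ge4$, [GKM] smooths the archimedean singularities, assuming Artin's conjecture. Arthur [Ar17, Ar18] posed the problems of Poisson summation for $\mathrm{GL}_n$ and of locating the Speh representations in the dual sum.
* Yang [Ya] extended the Jacquet–Zagier formula [JZ] to $\mathrm{GL}_n$ in coarse form. It contains versions of the terms called $\Theta$, $Z_{(n)}$ and $Z_{(1^n)}$ below, and relates $Z_{(n)}$ to intertwining operators. Everything else is collected in one singular term, whose treatment he restricts to $n\le4$.

I know of no earlier isolation of a residual representation of dimension greater than one.

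### 1.2. Notation

Let $F$ be a number field, $\mathbb A$ its adeles, and $\psi$ a nontrivial character of $F\backslash\mathbb A$. Write $[X]=X(F)\backslash X(\mathbb A)$ and $|g|=|\det g|$.

The group $G=\mathrm{GL}_n$, $n\ge2$, acts on the right on $V=F^n$. Put $V_k=\langle e_1,\dots,e_k\rangle$. Standard parabolic subgroups are block *lower* triangular, $N$ is the lower unitriangular group, and $\mathbf K$ is the usual maximal compact subgroup. Let $z_t$ be the idele of norm $t$ that has equal positive components at the infinite places and is $1$ elsewhere. Let $A_+$ be the group of scalars $z_t$.

Unipotent groups carry Tamagawa measure, and maximal compact subgroups have volume one. A fixed measure on $\mathbb A^\times$ then gives measures on all $\mathrm{GL}_r(\mathbb A)$ by the Iwasawa decomposition. The measure on $\mathrm{GL}_r(\mathbb A)^1$ is defined by $dg=dg^1\,d|g|/|g|$.

Throughout, $f\in C_c^\infty(A_+\backslash G(\mathbb A))$ is $\mathbf K$-finite on both sides, and $\pi(f)$ is the integral over $G(\mathbb A)^1$. We write $I_{\rm ell}(f)$ for the regular elliptic part of the trace formula. We write $I_{\rm cusp}(f)$ and $I_{\rm res}(f)$ for the cuspidal and residual traces.

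Fix a $\mathbf K$-finite Schwartz function $\Phi$ on $\mathbb A^n$, and put $\Phi_s(g)=\Phi(e_1g)|g|^s$. For $a\in\mathbb A^{n-1}\times F^\times$ define $\gamma_a$ by $e_i\gamma_a=a_ie_1+e_{i+1}$, where $e_{n+1}=0$. Its characteristic polynomial is $x^n-a_1x^{n-1}-\dots-a_n$. Set
$$\theta(a,s)=\int_{G(\mathbb A)}f(g^{-1}\gamma_ag)\,\Phi_s(g)\,dg,\qquad \Theta(f,s)=\sum_{a\in F^{n-1}\times F^\times}\theta(a,s).$$
Let $\hat\theta(\xi,a_n,s)$ be the Fourier transform of $\theta$ in $a_1,\dots,a_{n-1}$. Write $\Theta=\Theta_{\rm ell}+\Theta_{\rm red}$, according as the polynomial is irreducible or not. Then $\Theta_{\rm ell}$ has residue $\hat\Phi(0)I_{\rm ell}(f)$ at $s=1$ (see §6).

For $0\le k\le n$ put
$$U_k=\{u\in N:V(u-1)\subset V_k\},\qquad R_k=U_k\rtimes\mathrm{GL}_{n-k},\qquad \psi_k(u)=\psi\Big(\sum_{i<k}u_{i+1,i}\Big).$$
Here $\mathrm{GL}_{n-k}$ is the lower right block. Let $\lambda$ be a partition of $n$ with $k$ parts. For $\gamma\in G(F)$ put $W_i=V_k+V_k\gamma+\dots+V_k\gamma^{i-1}$. Let $X_\lambda$ be the set of $\gamma$ with $\dim W_i=\sum_j\min(\lambda_j,i)$ for all $i$. Define the geometric distribution
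$$Z_\lambda(f,s)=\int_{R_k(F)\backslash G(\mathbb A)}\Phi_s(g)\int_{[U_k]}\sum_{\gamma\in X_\lambda}f(g^{-1}\gamma ug)\,\psi_k(u)\,du\,dg .$$

### 1.3. Results

In Theorems A and B we assume $\operatorname{Re}s>s_0$, where $s_0$ depends only on $n$.

**Theorem A (Poisson summation).**

1. *We have $\Theta(f,s)=\sum_{a_n\in F^\times}\sum_{\xi\in F^{n-1}}\hat\theta(\xi,a_n,s)$, and both sides converge absolutely. The terms with $\xi=0$ sum to $Z_{(n)}(f,s)$.*
2. *With $\Sigma$ defined in (2.2),*
$$\Theta(f,s)+\Sigma(f,s)=\sum_{\lambda\vdash n}Z_\lambda(f,s).$$
*The term $\Sigma(f,s)$ is zero if $f$ vanishes at every element whose characteristic polynomial has discriminant $0$.*

Let $m_d$ be the multiplicity of $d$ in $\lambda$, and put $H_\lambda=\prod_d\mathrm{GL}_{m_d}$. Its dual group is the centralizer of the homomorphism $\mathrm{SL}_2\to\mathrm{GL}_n(\mathbb C)$ of type $\lambda$. For a representation $\sigma=\otimes_d\sigma_d$ of $H_\lambda(\mathbb A)$, let $\Pi_s(\sigma)$ be the representation of $G(\mathbb A)$ induced from
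$$\bigotimes_d\bigotimes_{i=1}^d\sigma_d|\cdot|^{s(i-\frac{d+1}2)}.$$
Thus $\Pi_1$ is Arthur's transfer from $H_\lambda$ to $G$ on Satake parameters. Let $\mathcal A_\lambda$ be the set of $\sigma$ such that $\Pi_s(\sigma)$ is trivial on $A_+$ and each $\sigma_d$ is unitary cuspidal or induced from a unitary cuspidal representation.

**Theorem B (descent to the centralizer).** *Let $f$ be bi-invariant under $\mathbf K^S$, where $S$ is a finite set of places containing the infinite ones. There is a finite complex measure $\mu_{\lambda,s}$ on the part of $\mathcal A_\lambda$ unramified outside $S$ such that*
$$Z_\lambda(f*h,s)=\int\hat h(\Pi_s(\sigma))\,d\mu_{\lambda,s}(\sigma)$$
*for all $h$ in the spherical Hecke algebra outside $S$. Its total variation grows at most polynomially in $\operatorname{Im}s$. It can have atoms only if $\lambda=(d^m)$ is rectangular, and then only at cuspidal $\sigma$.*

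By Mœglin and Waldspurger [MW89], the discrete spectrum of $G$ consists of the representations $\mathrm{Speh}(\sigma,d)$, each occurring once. Here $n=dm$ and $\sigma$ is cuspidal on $\mathrm{GL}_m$. So the possible atoms are in bijection with the discrete spectrum. Put $Z_{d,\sigma}(f,s)=\mu_{(d^m),s}(\{\sigma\})$.

**Theorem C (isolation of the Speh representations).** *The function $Z_{d,\sigma}(f,s)$ continues meromorphically to $\operatorname{Re}s>0$, with at most simple poles at $s=1,\frac12,\dots,\frac1d$, and*
$$\operatorname*{Res}_{s=1}Z_{d,\sigma}(f,s)=\hat\Phi(0)\operatorname{tr}\mathrm{Speh}(\sigma,d)(f).$$
*Away from these points, $\sum_\sigma|Z_{d,\sigma}(f,s)|$ converges locally uniformly and grows at most polynomially in vertical strips.*

These theorems give an exact formula in which no analytic continuation appears. Take $\hat\Phi(0)=1$. Let $q(s)$ be $e^{s^2}$ times a polynomial, with $q(1)=1$, with $q(0)=0$, and with $q(1/j)=q(1-1/j)=0$ for $2\le j\le n$. Put ${}^tf(x)=f({}^tx)$. For any of the above families $D$, and $c>s_0$, define
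$$D^\natural(f)=\frac1{2\pi i}\int_{\operatorname{Re}s=c}\Big(q(s)D(f,\Phi,s)-q(1-s)D({}^tf,\hat\Phi,s)\Big)ds .$$
Let $\mathrm{Eis}$ be the part of $Z_{(1^n)}$ coming from the noncuspidal members of $\mathcal A_{(1^n)}$.

**Corollary D.** *We have*
$$I_{\rm ell}(f)+\Theta^\natural_{\rm red}(f)+\Sigma^\natural(f)-\sum_{\lambda\ne(1^n)}Z^\natural_\lambda(f)=I_{\rm cusp}(f)+\mathrm{Eis}^\natural(f).\tag{1.1}$$
*The terms $\Theta^\natural_{\rm red}$ and $\Sigma^\natural$ vanish if one local component of $f$ is supported on regular elliptic elements. Moreover:*

1. *The atomic part $\sum_{d\ge2}\sum_\sigma Z_{d,\sigma}^\natural(f)$ of the subtracted terms equals $I_{\rm res}(f)$ plus the same integrals taken over $\operatorname{Re}s=\varepsilon$, for any $0<\varepsilon<1/n$.*
2. *Let $\sum_{\mathfrak a}h_{\mathfrak a}N\mathfrak a^{-z}$ be the basic function outside $S$ of an algebraic representation $r$ of $\mathrm{GL}_n(\mathbb C)$. Apply the left side of (1.1) to each $f*h_{\mathfrak a}$ and form the Dirichlet series. For $\operatorname{Re}z$ large it equals*
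$$\sum_{\pi\ \rm cuspidal}\operatorname{tr}\pi(f)\,L^S(z,\pi,r)+\int L^S(z,\pi,r)\,d\mu(\pi),$$
*where $\mu$ is a finite measure on representations induced from unitary cuspidal ones. Under the Ramanujan conjecture for $\mathrm{GL}_m$, $m\le n$, it converges absolutely for $\operatorname{Re}z>1$, for every $r$.*

The last property is the purpose of the removal proposed in [FLN].

### 1.4. Scope and sources

I do not prove continuation to $z=1$, and I do not estimate the left side of (1.1) by geometric means. The non-atomic parts of the $Z_\lambda$ are identified by Theorem B, but are not compared individually with Arthur's weighted characters. The strata $X_\lambda$ belong to successive Poisson summations. They are not the strata of a single dual lattice conjectured in [Ar18].

The weight $\Phi_s$ is due to Jacquet and Zagier. Warade [Wa] has used it for Beyond Endoscopy on $\mathrm{GL}_2$. The successive Fourier expansions are those of Piatetski-Shapiro and Shalika, which Yang applied to the kernel. The partition attached to $\gamma$ is its list of controllability indices [Br]. In rank one, the link between the dual sum and the Kuznetsov formula goes back to Rudnick's thesis; see [Sa]. I recall that Sakellaridis and Wan have announced transfer operators between the Kuznetsov and Selberg formulas for $\mathrm{GL}_n$; these are not used here.

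## 2. Iterated Poisson summation

Let $X_k$ be the set of $\gamma\in G(F)$ such that no proper $\gamma$-stable subspace contains $V_k$. Then $X_1\subset\dots\subset X_n=G(F)$.

The element $\gamma$ induces surjections $W_i/W_{i-1}\to W_{i+1}/W_i$. Hence $X_k$ is the disjoint union of the $X_\lambda$ for $\lambda$ with $k$ parts. Each $X_\lambda$ is stable under conjugation by $R_k(F)$. It is also stable under multiplication by $U_k(F)$, because $W_{i+1}=V_k+W_i\gamma$ and $U_k$ acts trivially on $V/V_k$.

Let $j\in\{k-1,k\}$. Let $Y\subset X_k$ be stable under $R_k(F)$-conjugation and $U_j(F)$-multiplication. Put
$$J_{k,j}(Y)=\int_{R_k(F)\backslash G(\mathbb A)}\Phi_s(g)\sum_{\gamma\in Y/U_j(F)}\Big(\int_{U_j(\mathbb A)}f(g^{-1}\gamma ug)\psi_k(u)\,du\Big)dg .$$
Thus $Z_\lambda=J_{k,k}(X_\lambda)$.

**Lemma 1.** *If $c=\operatorname{Re}s>2n^2+1$, the sum over $\gamma$ and the integral over $g$ converge absolutely together.*

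*Proof.* By reduction theory for $\mathrm{GL}_{n-k}$, it suffices to integrate over $g=u_0t\kappa$ with $u_0\in[N]$, $\kappa\in\mathbf K$ and $t$ diagonal. Here $t_1,\dots,t_k\in\mathbb A^\times$. The other $t_i$ lie in $F^\times\backslash\mathbb A^\times$ and satisfy $|t_i|\ll|t_{i+1}|$ for $k<i<n$. Put
$$\alpha_i=t_{i+1}/t_i\quad(i<k),\qquad \Delta=\prod_{i<k}\max(1,|\alpha_i|).$$
Let $t_{\max}$ and $t_{\min}$ be the extreme values of the $|t_i|$. Let $\Omega$ be the compact set $\operatorname{supp}f\cap G(\mathbb A)^1$. We use three estimates.

*Oscillation.* Let $i<k$ and $x\in\mathbb A$. Translating $f$ on the right by $\kappa^{-1}(1+xE_{i+1,i})\kappa$ multiplies the inner integral by $\psi(-x\alpha_i)$. Taking $x$ finite shows that the integral vanishes unless the finite part of $\alpha_i$ lies in a fixed compact set $\mathcal C$. Differentiating in the infinite part of $x$ then bounds it, for every $M$, by a constant times
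$$\prod_{i<k}\Psi_M(\alpha_i)\int_{U_j(\mathbb A)}1_\Omega(g^{-1}\gamma ug)\,du,\qquad \Psi_M(\alpha)=1_{\mathcal C}(\alpha_{\rm fin})(1+\|\alpha_\infty\|)^{-M}.$$

*Counting.* The sum over $\gamma$ of the last integral is at most the number of $\gamma\in G(F)$ with $g^{-1}\gamma g\in\Omega\Omega^{-1}$. Choose the entries $\gamma_{ab}$ in order of decreasing $b-a$. Each has $O(\max(1,|t_a/t_b|))$ possible values. So the number is $O((t_{\max}/t_{\min})^{n^2})$.

*Support.* Let $\gamma\in X_k$ and $k\le i<n$. Since $V_i$ is not $\gamma$-stable, some entry $\gamma_{ab}$ with $a\le i<b$ is nonzero. Choose one with $b-a$ maximal. It is unchanged by multiplication by $N(\mathbb A)$ on either side. So $g^{-1}\gamma ug\in\Omega$ forces $|t_{i+1}|\ll|t_b|\ll|t_a|$. By induction on $i$ we get $t_{\max}\ll|t_1|\Delta$.

Put $r_i=|t_i/t_1|\ll\Delta$. Then $t_{\max}/t_{\min}\ll\Delta^n\prod r_i^{-1}$. The Iwasawa Jacobian is at most $(t_{\max}/t_{\min})^{n^2}$. The integrand is therefore
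$$\ll|\Phi(t_1e_1\kappa)|\,|t_1|^{nc}\,\Delta^{2n^3}\prod_{i\ge2}r_i^{\,c-2n^2}\prod_{i<k}\Psi_M(\alpha_i).$$
Integration over the $t_i$ with $i>k$ gives a power of $\Delta$, which is absorbed by increasing $M$. What remains are convergent Tate integrals in $t_1$ and the $\alpha_i$. ∎

For $k<n$, let $\operatorname{col}(u)$ be the part of the $k$-th column of $u$ below the diagonal. It identifies $U_k/U_{k-1}$ with $\mathbb G_a^{n-k}$. Poisson summation on this group turns the sum over $\gamma$ in $J_{k,k-1}(X_k)$ into
$$\sum_{\gamma\in X_k/U_k(F)}\ \sum_{\xi\in V/V_k}\int_{U_k(\mathbb A)}f(g^{-1}\gamma ug)\,\psi_k(u)\,\psi(\xi\operatorname{col}(u))\,du.\tag{2.1}$$
The nonzero $\xi$ form one $R_k(F)$-orbit, and the stabilizer of $e_{k+1}$ is $R_{k+1}(F)$. For $\xi=e_{k+1}$ the character is $\psi_{k+1}$. By Lemma 1 we may unfold, which gives
$$J_{k,k-1}(X_k)=J_{k,k}(X_k)+J_{k+1,k}(X_k).$$
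Also $J_{n,n-1}=J_{n,n}$. Summing over $k$ gives
$$J_{1,0}(X_1)+\Sigma=\sum_\lambda Z_\lambda,\qquad \Sigma:=\sum_{k=1}^{n-1}J_{k+1,k}(X_{k+1}\setminus X_k).\tag{2.2}$$

The group $R_1$ is the stabilizer of $e_1$, and $X_1$ is the set of $\gamma$ for which $e_1$ is cyclic. So $R_1(F)$ acts freely on $X_1$, with the $\gamma_a$ as orbit representatives. Hence $J_{1,0}(X_1)=\Theta$.

The key observation is that the $\gamma_a$ with given $a_n$ form exactly the coset $\gamma_{(0,\dots,0,a_n)}U_1$, with $(a_1,\dots,a_{n-1})=\operatorname{col}(u)$. It follows that $R_1(F)$ acts simply transitively on the cosets in $X_1/U_1(F)$ of given determinant. Unfolding by this action turns (2.1), for $k=1$, into $\sum\hat\theta(\xi,a_n,s)$. Lemma 1 for $J_{1,1}$ and $J_{2,1}$ gives absolute convergence. The next lemma completes the proof of Theorem A.

**Lemma 2.** *If $f$ vanishes on the elements of discriminant $0$, then $\Sigma=0$.*

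*Proof.* Fold $J_{k+1,k}(X_{k+1}\setminus X_k)$ back to an integral over $R_k(F)\backslash G(\mathbb A)$. The integrand is a sum of terms as in (2.1). It runs over the pairs $(\gamma,\xi)$ such that the $\gamma$-stable subspace $W$ generated by $V_k$ is proper and the image $\bar\xi$ of $\xi$ is cyclic in $V/W$.

Unfold so that $W=V_l$, with $k\le l<n$. The stabilizer of $W$ in $R_k$ contains $Y=1+\operatorname{Hom}(V/W,W)$ as a normal subgroup, and $\Phi_s$ is left $Y(\mathbb A)$-invariant. So we may first average over $g\mapsto yg$ with $y\in[Y]$.

Fix $\bar\xi\ne0$. The corresponding set of $\gamma$ is stable under multiplication by $U_k(F)Y(F)$. Summing over the lifts $\xi$ of $\bar\xi$ leaves a Fourier coefficient along $U_{k-1}(U_k\cap Y)$. Expand it in a Fourier series along $U^*=U_{k-1}Y$. The result is a sum of terms
$$\int_{U^*(\mathbb A)}f(g^{-1}\gamma ug)\,\chi_\Xi(u)\,du .$$
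Here $\Xi\in\operatorname{Hom}_F(W/V_{k-1},V/W)$ satisfies $e_k\Xi=\bar\xi$. The character $\chi_\Xi$ is $\psi_k$ on $U_{k-1}$ and is $1+X\mapsto\psi(\operatorname{tr}X\Xi)$ on $Y$.

Replacing $g$ by $yg$ multiplies such a term by $\chi_\Xi(\gamma^{-1}y\gamma y^{-1})$. Its average over $[Y]$ is therefore zero unless $\gamma_W\Xi=\Xi\gamma_{V/W}$.

Suppose that this relation holds. It then holds also for $\gamma u$ with $u\in U^*(\mathbb A)$, since $u$ acts trivially on $V/W$ and on $W/V_{k-1}$. So the nonzero space $W\Xi$ is both a quotient of $W$ and a stable subspace of $V/W$. The characteristic polynomial of $\gamma u$ thus has a nonconstant square factor, and the integrand vanishes. ∎

## 3. From $Z_\lambda$ to a kernel on $H_\lambda$

Fix $\lambda$ with $k$ parts. A *box* is a pair $b=(i,d)$ with $1\le i\le d\le n$. We call $i$ its *level*, and we order boxes lexicographically. Write $V=\bigoplus_bV_b$ as a sum of consecutive coordinate subspaces, with $\dim V_{(i,d)}=m_d$, possibly zero. The boxes of level one make up $V_k$.

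Let $P=LN_P$ be the corresponding standard parabolic subgroup. Put $b^+=(i+1,d)$, with $i+1$ read modulo $d$. Let $w$ be the permutation matrix that maps each $V_{b^+}$ onto $V_b$, preserving the order of the basis. It normalizes $L$, and $(w^{-1}\ell w)_b=\ell_{b^+}$.

Let $Q=(G'\times G'')N_Q$ be the stabilizer of $V_k$, where $G'=\mathrm{GL}_k$ and $G''=\mathrm{GL}_{n-k}$. Put $P'=P\cap G'$, $P''=P\cap G''$, $N'=N\cap G'$ and $L''=L\cap G''$. We identify $H=H_\lambda$ with $L\cap G'$.

**Lemma 3.** *The set $X_\lambda$ is the disjoint union of the sets $(\beta_1\beta)^{-1}P(F)wP(F)\beta_2\beta$, for $\beta_1,\beta_2\in P'(F)\backslash G'(F)$ and $\beta\in P''(F)\backslash G''(F)$.*

*Proof.* The set $X_\lambda$ is stable under inversion, because $W_i(\gamma^{-1})=W_i(\gamma)\gamma^{1-i}$. So we may prove the statement with $w^{-1}$ in place of $w$.

To $\gamma\in X_\lambda$ attach the subspaces
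$$\mathcal F_{(i,d)}=\{v\in W_i:v\gamma^{d+1-i}\in W_d\},\qquad \mathcal F'_{(1,d)}=V_k\cap W_d\gamma,$$
and put $\mathcal F'_{(i,d)}=\mathcal F_{(i,d)}$ for $i\ge2$. The surjections between the spaces $W_i/W_{i-1}$ give $\dim\mathcal F_{(i,d)}/W_{i-1}=m_i+\dots+m_d$. The equality $V_k+W_d\gamma=W_{d+1}$ gives $\dim\mathcal F'_{(1,d)}=m_1+\dots+m_d$. So $\mathcal F$ and $\mathcal F'$ are flags of type $P$ that contain $V_k$ and agree above it.

Replacing $\gamma$ by $(\beta_1\beta)^{-1}\gamma\beta_2\beta$ replaces these flags by $\mathcal F\beta_1\beta$ and $\mathcal F'\beta_2\beta$. It remains to find the $\gamma$ for which both are standard. Let $W_i$ and $\mathcal F_b$ now denote the standard spaces, and put $\mathcal F_{(d+1,d)}=W_d$. The conditions on $\gamma$ are
$$W_i\gamma+V_k=W_{i+1},\qquad \mathcal F_{(i,d)}\gamma+W_i=\mathcal F_{(i+1,d)},\qquad V_k\cap W_d\gamma=\mathcal F_{(1,d)}.$$
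They are invariant under $P$ on both sides, so by the Bruhat decomposition it suffices to test permutation matrices. The matrix $w^{-1}$ satisfies them. Conversely, the second condition forces a permutation matrix to map $V_{(i,d)}$ onto $V_{(i+1,d)}$ for $i<d$. The third then forces it to map $V_{(d,d)}$ onto $V_{(1,d)}$. ∎

**Lemma 4.** *Let $\mathcal N$ be the group of pairs $(u_1,u_2)$ in $N_QN_{P''}$ with $u_1\equiv u_2\bmod N_Q$, acting by $x\mapsto u_1^{-1}xu_2$. For $x\in L(F)w$, it acts transitively on $N_PxN_P$.*

*Proof.* By inversion we may take $x\in L(F)w^{-1}$. Orbits of unipotent groups on affine varieties are closed, so it suffices to compare tangent spaces.

Put $\mathfrak g_{b,b'}=\operatorname{Hom}(V_b,V_{b'})$. Then $\mathfrak n_P=\bigoplus_{b>b'}\mathfrak g_{b,b'}$ and $x^{-1}\mathfrak g_{b,b'}x=\mathfrak g_{b^+,b'^+}$. After translation by $x^{-1}$, the tangent space of $N_PxN_P$ is $\mathfrak n_P+x^{-1}\mathfrak n_Px$. That of the $\mathcal N$-orbit is
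$$\mathfrak t=\mathfrak n_Q+\{X-x^{-1}Xx:X\in\mathfrak n_Q+\mathfrak n_{P''}\}.$$

Call $(b,b')$ *good* if $\mathfrak g_{b,b'}\subset\mathfrak t$. It is good if $b'$ has level one and $b$ does not. If $b>b'$ and $b$ has level at least two, then $(b,b')$ is good if and only if its shift $(b^+,b'^+)$ is good. We must show that every pair $b>b'$ and its shift are good.

If $b$ has larger level than $b'$, shift backwards until $b'$ has level one. This shows that the pair and its shift are good.

Otherwise $b=(i,d)$ and $b'=(i,d')$ with $d>d'$. Forward shifts lead to the good pair $((d'+1,d),(1,d'))$. This treats the shift of $(b,b')$, and also $(b,b')$ itself if $i\ge2$. If $i=1$, then $(b,b')$ is the shift of $((d,d),(d',d'))$, which belongs to the first case. ∎

Suppose a unipotent $F$-group acts transitively on a variety with a rational point. Averaging a sum over the rational points by this group gives the integral over the adelic points, with the Tamagawa measure of an invariant form. By Lemma 4, averaging a sum over $P(F)wP(F)$ by $[\mathcal N]$ is therefore the same as averaging it by $[N_P]^2$. Put
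$$\mathcal K(x_1,x_2)=\int_{[N_P]^2}\sum_{\gamma\in P(F)wP(F)}f(x_1^{-1}u_1^{-1}\gamma u_2x_2)\,du_1du_2,$$
$$\mathcal K_s(x_1,x_2)=\int_{[L'']}\mathcal K(\ell x_1,\ell x_2)\,|\ell|^s\delta_P(\ell)^{-1}d\ell .$$

Insert Lemma 3 into the definition of $Z_\lambda$, and unfold the sum over $\beta$. Use $U_k=N'N_Q$ and the Iwasawa decomposition for the parabolic subgroup $G'P$. The two integrals over $[N_Q]$ and the integral over $[N_{P''}]$ make up the average over $[\mathcal N]$. We obtain
$$Z_\lambda(f,s)=\int_{\mathbf K}\int_{N'(\mathbb A)\backslash G'(\mathbb A)}\Phi_s(g'\kappa)\,\mathcal W(g',\kappa)\,dg'\,d\kappa,\tag{3.1}$$
where
$$\mathcal W(g',\kappa)=\delta_Q(g')^{-1}\int_{[N']^2}\sum_{\beta_1,\beta_2}\mathcal K_s(\beta_1n_1g'\kappa,\beta_2n_2g'\kappa)\,\psi_k(n_1^{-1}n_2)\,dn_1dn_2 .$$
The rearrangements take place with $g'$ and $\kappa$ fixed. They converge absolutely by the counting and support estimates of Lemma 1, with $t_1,\dots,t_k$ fixed.

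We now show that $\mathcal K_s$ is an automorphic kernel on $H$. Let $N_w=N_P\cap wN_Pw^{-1}$. For $\ell\in L(\mathbb A)$ put
$$f^L_{x_1,x_2}(\ell)=\delta_P(\ell)^{-1/2}\int_{N_w(\mathbb A)\backslash N_P(\mathbb A)}\int_{N_P(\mathbb A)}f(x_1^{-1}u_1^{-1}wu_2\ell x_2)\,du_2\,du_1 .$$
Then $\mathcal K(x_1,x_2)=\sum_{\gamma\in L(F)}f^L_{x_1,x_2}(\gamma)$. A change of variables gives
$$f^L_{\ell_1x_1,\ell_2x_2}(\ell)=\delta_P(\ell_1\ell_2)^{1/2}f^L_{x_1,x_2}(w^{-1}\ell_1^{-1}w\,\ell\,\ell_2).\tag{3.2}$$

Define a map $p:L\to H$, a character $\chi$ of $L(\mathbb A)$, and a character $\omega$ of $H(\mathbb A)$ by
$$p(\ell)_d=\ell_{(d,d)}\cdots\ell_{(1,d)},\qquad\chi(\ell)=\prod_{(i,d)}|\ell_{(i,d)}|^{i-\frac{d+1}2},\qquad\omega(y)=\prod_d|y_d|^{\frac{d-1}2}.$$
Our transfer of $f$ to $H$ is the fibre integral
$$f^H_{x_1,x_2}=p_*(\chi^sf^L_{x_1,x_2}).$$
It is invariant under $p(A_+)$. By (3.2), for $y,y'\in H(\mathbb A)$,
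$$f^H_{yx_1,y'x_2}(\,\cdot\,)=(\delta_P^{1/2}\omega^s)(yy')\,f^H_{x_1,x_2}(y^{-1}\cdot y').\tag{3.3}$$

**Lemma 5.** *Let $c=\operatorname{Re}s$ be large and $\kappa_1,\kappa_2\in\mathbf K$. Then $f^H_{\kappa_1,\kappa_2}$ is smooth, of level independent of the $\kappa_i$. Each of its two-sided derivatives lies in $L^1(p(A_+)\backslash H(\mathbb A))$, with norm bounded uniformly in the $\kappa_i$ and polynomially in $\operatorname{Im}s$. Moreover,*
$$\mathcal K_s(y\kappa_1,y'\kappa_2)=(\delta_P^{1/2}\omega^s)(yy')\sum_{\gamma\in H(F)}f^H_{\kappa_1,\kappa_2}(y^{-1}\gamma y').\tag{3.4}$$

*Proof.* The integral of $\chi^c|f^L|$ over $A_+\backslash L(\mathbb A)$ is majorized by the intertwining integral for $w$ on the representation induced from the character $\chi^c$.

The pairs $b<b'$ with $b^+>b'^+$ are $b=(i,d)$ and $b'=(d',d')$ with $i<\min(d,d')$. For such a pair, the exponents of $\chi$ differ by $(d+d')/2-i\ge1$. So the intertwining integral converges for large $c$, by the Gindikin–Karpelevich formula.

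Apply this to a function that dominates all small translates of $|f|$. It follows that the fibre integrals converge locally uniformly. By (3.3), translations and derivatives of $f^H$ come from translations and derivatives of $f$. This proves the first assertions.

For (3.4) we may treat each $d$ separately. Let $\ell_2,\dots,\ell_d$ be the components of $\ell\in L''(\mathbb A)$. By (3.2), the argument of $f^L$ is
$$x=(\ell_2^{-1}\gamma_1y',\ \ell_3^{-1}\gamma_2\ell_2,\ \dots,\ y^{-1}\gamma_d\ell_d).$$
We have $p(x)=y^{-1}\gamma_d\cdots\gamma_1y'$ and $|\ell|=\chi(x)\omega(yy')$. The sums over $\gamma_1,\dots,\gamma_{d-1}$ unfold the integral over $[L'']$ to the integral over a fibre of $p$. ∎

## 4. Proof of Theorem B

Let $R$ be the regular representation on $\mathcal H=L^2(p(A_+)H(F)\backslash H(\mathbb A))$. The sum in (3.4) is the kernel of $R(f^H_{\kappa_1,\kappa_2})$. Let $B$ be a bounded operator on $\mathcal H$ that commutes with $R$.

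By Lemma 5 and the usual parametrix argument, $f^H_{\kappa_1,\kappa_2}$ is a finite sum of convolutions $g_1*g_2*g_3$. Here $g_2$ is a derivative of $f^H_{\kappa_1,\kappa_2}$. The functions $g_1,g_3$ are fixed, compactly supported, and as differentiable as we wish.

So the kernel $k^B(y,y')$ of $BR(f^H_{\kappa_1,\kappa_2})$ is a finite sum of inner products $(BR(g_2)v'_{y'},v_y)$. The vectors $v_y$ and $v'_{y'}$ come from the kernels of $R(g_1)$ and $R(g_3)$ by fixing one variable. The counting estimate of Lemma 1 bounds their norms and gives
$$|k^B(y,y')|\ll\|B\|\,\|y\|^{n^2}\|y'\|^{n^2}.\tag{4.1}$$
Here $y,y'$ lie in a Siegel set, and $\|y\|$ is the ratio of the largest to the smallest norm of an entry in the diagonal part of $y$.

Define $Z^B_\lambda$ by using $k^B$ in (3.4) and inserting the result in (3.1). This is consistent by (3.3).

**Lemma 6.** *For $c>s_0$ we have $|Z_\lambda^B|\ll\|B\|$, with a constant polynomial in $\operatorname{Im}s$. If a sequence $B_i$ converges strongly to $B$, then $Z_\lambda^{B_i}\to Z_\lambda^B$.*

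*Proof.* Let $g'=n't$ with $n'\in N'(\mathbb A)$ and $t$ diagonal in $G'(\mathbb A)$. Choose each representative $\beta\in P'(F)\backslash G'(F)$ so that the $H$-component $y_\beta$ of $\beta g'$ lies in a Siegel set. We claim that
$$\sum_\beta\omega(y_\beta)^c\,\delta_{P'}(y_\beta)^{1/2}\|y_\beta\|^{n^2}\ll t_{\max}^{\,c(n-k)/2}(t_{\max}/t_{\min})^{C},\tag{4.2}$$
where $C$ depends only on $n$.

Both sides scale in the same way under the centre of $G'$, so assume $t_{\max}=1$. After a rational translation, $n'$ lies in a fixed compact set and each $t_i$ lies in a fixed compact set times $A_+$.

Let $t'$ be the diagonal part of $y_\beta$, and put $T_a=|t'_{a+1}\cdots t'_k|$ and $v_a=(e_1\wedge\dots\wedge e_a)\beta$. Then $|t'_1\cdots t'_a|=\|v_ag'\|$, for the standard adelic norm. An extreme nonzero coordinate of $v_a$ is unchanged by $n'$. So $\|v_ag'\|$ is at least a product of $a$ of the $|t_i|$, with distinct indices. Hence $T_a\le1$ for all $a$.

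Write $\omega=\omega(y_\beta)$. Then $\omega^2=\prod_{j\ge1}T_{m_1+\dots+m_j}$. So $\omega\le1$, and $T_a\ge\omega^2t_{\min}^k$ at every block boundary $a$, including $0$ and $k$. Apply this to the first and last entries of each block, and use the Siegel inequalities. We get $|t_i'|^{\pm1}\ll\omega^{-2}t_{\min}^{-k}$ for all $i$.

The term for $\beta$ in (4.2) is thus $O(\omega^c(\omega t_{\min})^{-C_1})$. At block boundaries we also have $\|v_a\|\ll\omega^{-2}t_{\min}^{-k}$. The number of rational flags of bounded height grows polynomially, so $O((\epsilon t_{\min})^{-C_2})$ cosets have $\omega\ge\epsilon$. A dyadic sum proves (4.2) for $c>C_1+C_2$.

The oscillation argument of Lemma 1 applies without change to the integral over $n_2$. Combining it with (4.1) and (4.2) gives
$$|\mathcal W^B(t,\kappa)|\ll\|B\|\,t_{\max}^{\,c(n-k)}(t_{\max}/t_{\min})^{2C}\prod_{i<k}\Psi_M(\alpha_i).$$
Since $t_{\max}\le|t_1|\Delta$ and $C$ is independent of $c$, the integral (3.1) converges for large $c$ as in Lemma 1. The last assertion follows by dominated convergence. ∎

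Let $\mathcal O\mapsto B_{\mathcal O}$ be the projection-valued measure of the spectral decomposition of $\mathcal H$. By Lemma 6,
$$\mu_{\lambda,s}(\mathcal O)=Z_\lambda^{B_{\mathcal O}}(f,s)$$
is a finite complex measure, with total variation polynomial in $\operatorname{Im}s$.

*Support.* By Langlands' spectral decomposition [MW95], the part of $\mathcal H$ outside $\mathcal A_\lambda$ is built from discrete data with a residual factor. Residual representations are not generic, by [MW89]. So smooth vectors in this part have zero Whittaker coefficients.

Now unfold the integral over $n_1$ in (3.1) by the Bruhat decomposition of $P'\backslash G'$. As usual only the open cell contributes, and it gives an integral of Whittaker coefficients on $H$. Hence $\mu_{\lambda,s}$ is carried by $\mathcal A_\lambda$.

*Atoms.* An atom must occur discretely in $\mathcal H$. This requires $H$ to have a single factor, so that $\lambda$ is rectangular. A discrete member of $\mathcal A_\lambda$ is cuspidal.

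*Hecke operators.* By (3.2), $f^L_{\kappa_1,\kappa_2}$ is spherical outside $S$. Replacing $f$ by $f*h$ replaces it by $f^L_{\kappa_1,\kappa_2}*h_L$, where $h_L$ is the normalized constant term of $h$. On a pure tensor, $p_*$ is the convolution of the factors. Since spherical Hecke algebras are commutative, $f^H$ is replaced by $f^H*p_*(\chi^sh_L)$.

The eigenvalue of $p_*(\chi^sh_L)$ on $\sigma$ is $\hat h(\Pi_s(\sigma))$. So $Z_\lambda(f*h,s)=Z_\lambda^B(f,s)$, where $B$ is multiplication by this bounded function of $\sigma$. By Lemma 6, this is the integral in Theorem B. ∎

## 5. Proof of Theorem C

Let $\lambda=(d^m)$. Then $k=m$, $H=G'=\mathrm{GL}_m$ and $L=\mathrm{GL}_m^d$. Let $\sigma$ be cuspidal and trivial on $A_+$. Define
$$\mathcal E_s(g)=|g|^s\int_0^\infty\sum_{0\ne v\in V_m}\Phi(z_{t^{1/m}}vg)\,t^{ds}\,\frac{dt}t .$$
On $G'$ this is the mirabolic Eisenstein series at the point $ds$ [JS, §4]. It converges for $\operatorname{Re}ds>1$ and has at most simple poles at $ds=0,1$. Away from these it has moderate growth, uniformly in vertical strips. On the left, it is invariant under $N_Q(\mathbb A)$ and transforms under $G''(\mathbb A)$ by $|\cdot|^s$.

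Let $k_\kappa$ be the kernel of $\sigma(f^H_{\kappa,\kappa})$. Formulas (3.1) and (3.4), with the Rankin–Selberg unfolding [JS, §4], give
$$Z_{d,\sigma}(f,s)=\int_{\mathbf K}\int_{[G']^1}k_\kappa(y,y)\,\mathcal E_s(y\kappa)\,dy\,d\kappa.\tag{5.1}$$

### 5.1. The atom as a trace

For $\nu\in\mathbb C^d$, let $\mathcal I(\nu)$ be the $\mathbf K$-finite part of the representation induced from $\bigotimes_i\sigma|\cdot|^{\nu_i}$. We realize it in functions on $N_P(\mathbb A)L(F)\backslash G(\mathbb A)$. We identify these spaces for different $\nu$ by restriction to $L(\mathbb A)^1\mathbf K$, and put
$$\langle\varphi,\varphi'\rangle=\int_{\mathbf K}\int_{[L]^1}\varphi\,\overline{\varphi'} .$$
Let $\rho_i=i-\frac{d+1}2$. The standard intertwining operator $M(w,s\rho)$ maps $\mathcal I(s\rho)$ to $\mathcal I(sw\rho)$, where $w\rho=(\rho_d,\rho_1,\dots,\rho_{d-1})$.

Let $\mathsf E_s$ be multiplication by $\mathcal E_s$, followed by orthogonal projection onto $\sigma$ in the first factor of $L$. The exponents of $\mathcal E_s$ are $s(1-d,1,\dots,1)$, so $\mathsf E_s$ maps $\mathcal I(sw\rho)$ back to $\mathcal I(s\rho)$. We claim that
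$$Z_{d,\sigma}(f,s)=\operatorname{tr}\big(\mathsf E_s\,M(w,s\rho)\,\mathcal I(s\rho,f)\big).\tag{5.2}$$

View elements of $\mathcal I$ as functions from $\mathbf K$ to $\sigma^{\otimes d}$. By the definition of $f^L$ and by (3.2), the finite rank operator $M(w,s\rho)\mathcal I(s\rho,f)$ has kernel
$$\iota\circ\sigma^{\otimes d}(\chi^sf^L_{\kappa,\kappa'}),\qquad \iota(v_1\otimes\dots\otimes v_d)=v_d\otimes v_1\otimes\dots\otimes v_{d-1}.$$
For finite rank operators $B_i$ we have
$$\operatorname{tr}\big((E\otimes1\otimes\dots\otimes1)\,\iota\,(B_1\otimes\dots\otimes B_d)\big)=\operatorname{tr}(EB_d\cdots B_1).$$
The product $B_d\cdots B_1$ corresponds to $p_*$. Integration over $\kappa=\kappa'$ therefore gives (5.1), which proves the claim.

### 5.2. Continuation

Let $M(z)$ be the operator that exchanges two adjacent factors, where $z=\nu_{i+1}-\nu_i$. It is unitary for $\operatorname{Re}z=0$. It is holomorphic for $\operatorname{Re}z\ge0$ except for a simple pole at $z=1$ [MW89]. The operator $M(w,s\rho)$ is the composite of $M(s),M(2s),\dots,M((d-1)s)$. Together with the pole of $\mathcal E_s$ at $1/d$, this gives the continuation and the list of poles.

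To sum over $\sigma$, restrict to the finitely many $\mathbf K$-types of $f$. Let $\Lambda_\sigma$ be one plus the absolute value of the Casimir eigenvalue of $\sigma$. For an orthonormal basis $\varphi$ of these $\mathbf K$-types,
$$|Z_{d,\sigma}(f,s)|\le\|M(w,s\rho)\|\,\|\mathcal I(s\rho,f)\|\sum_\varphi\|\mathcal E_s\varphi\| .$$
In a vertical strip, away from the poles, we have the following bounds.

* The operator $\frac{z-1}{z+1}M(z)$ is bounded uniformly in $\sigma$. This holds on $\operatorname{Re}z=0$ by unitarity, and far to the right by absolute convergence. In between it is bounded for each $\sigma$ by the Maass–Selberg relations [MW95, IV.3], so Phragmén–Lindelöf applies.
* For every $M$ we have $\|\mathcal I(s\rho,f)\|\ll(1+|s|)^{2M}\Lambda_\sigma^{-M}$, by applying the Casimir operator to $f$.
* We have $\|\mathcal E_s\varphi\|\ll\Lambda_\sigma^C$, by the standard Sobolev bounds for the rapid decay of cusp forms.

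The number of $\varphi$ with $\Lambda_\sigma\le X$ grows polynomially in $X$. This proves the last assertion of Theorem C.

For $d=1$, the residue of $\mathcal E_s$ at $s=1$ is $\hat\Phi(0)$, and we are done. Assume from now on that $d\ge2$.

### 5.3. Facts about residual forms

For a permutation $\tau$, let $M^*(\tau)$ be the composite of rank-one operators along a reduced word, with each $M(1)$ replaced by its residue. It is the leading coefficient of $M(\tau,\nu)$, so it does not depend on the word. Let $\tau_j$ reverse the last $j$ factors. By [MW89], the map
$$\mathcal R\varphi=\lim_{\nu\to\rho}\prod_{i<d}(\nu_{i+1}-\nu_i-1)\,E(\varphi,\nu)$$
sends $\mathcal I(\rho)$ onto $\mathrm{Speh}(\sigma,d)$. We need two standard facts, with their constants.

**Inner product.** On $[G]^1$,
$$(\mathcal R\varphi,\mathcal R\varphi')=\langle\varphi,M^*(\tau_d)\varphi'\rangle.\tag{5.3}$$
By Langlands' formula [Ar80, §4], the inner product of $E(\varphi,\nu)$ and $E(\varphi',\nu')$, truncated at $X$, is
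$$\sum_{\tau,\tau'}\frac{e^{\eta(X)}}{\prod_i(\eta_{i+1}-\eta_i)}\langle M(\tau,\nu)\varphi,M(\tau',\nu')\varphi'\rangle,\qquad\eta=\tau\nu+\tau'\bar\nu' .$$
The volume constant is one, because the vectors $e_{i+1}-e_i$ span a lattice of covolume one in the coordinates $\log|\ell_i|$. The residue at $\nu'=\rho$ keeps only $\tau'=\tau_d$. In the subsequent residue at $\nu=\rho$, the term $\tau=1$ gives the right side of (5.3). The other terms tend to zero as $X\to\infty$.

**Constant terms.** The constant term of $E(\varphi,\nu)$ along the stabilizer of $V_l$ vanishes unless $l=jm$. In that case its terms are indexed by the $j$-element sets $\mathcal J\subset\{1,\dots,d\}$ of factors moved to the front. If $i\in\mathcal J$ and $i+1\notin\mathcal J$, with $i<d$, the term is regular along $\nu_{i+1}-\nu_i=1$. So only the set of the last $j$ factors survives in $\mathcal R\varphi$.

The constant term of $\mathcal R\varphi$ therefore lies in a twist of $\mathrm{Speh}(\sigma,j)\otimes\mathrm{Speh}(\sigma,d-j)$. For $j=1$ we get
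$$(\mathcal R\varphi)_Q=\mathcal R''M^*(w)\varphi,\tag{5.4}$$
where $\mathcal R''$ is the residue map for $G''$.

### 5.4. A mean value formula

For $m=1$, the proof of the next lemma is Weil's proof of Siegel's mean value theorem.

**Lemma 7.** *For $\phi,\phi'\in\mathrm{Speh}(\sigma,d)$ with $d\ge2$,*
$$\int_{\mathbf K}\int_{[G']^1\times[G'']^1}\mathcal E_1\,\phi_Q\,\overline{\phi'_Q}=\hat\Phi(0)\,(\phi,\phi').$$

*Proof.* We allow any Schwartz function $\Phi$. By linearity and polarization we may assume $\Phi\ge0$ and $\phi=\phi'$. Put $\vartheta_\Phi(g)=\sum_{0\ne v\in V}\Phi(vg)$. Unfolding, and applying Parseval's identity column by column, gives
$$\int_{[G]^1}|\phi|^2\vartheta_\Phi=\sum_{l=1}^n\int_{R_l(F)U_l(\mathbb A)\backslash G(\mathbb A)^1}\Big|\int_{[U_l]}\phi(ug)\psi_l(u)\,du\Big|^2\Phi(e_1g)\,dg .$$
The inner integral is a Whittaker coefficient on $\mathrm{GL}_l$ of a constant term of $\phi$. Since $\mathrm{Speh}(\sigma,j)$ is not generic for $j\ge2$, only $l=m$ contributes.

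The function $\phi_Q$ is cuspidal on $G'$. So the same computation on $G'$, read backwards, turns this term into
$$\int_{N_Q(\mathbb A)G'(F)G''(F)\backslash G(\mathbb A)^1}|\phi_Q(g)|^2\sum_{0\ne v\in V_m}\Phi(vg)\,dg .$$
Consider the positive central element of $G'\times G''$ whose two determinants have norms $t$ and $t^{-1}$. By (5.4), it multiplies $\delta_Q^{-1}|\phi_Q|^2$ by $t^{d-1}\cdot t=t^d$. Integration over $t$ therefore produces $\mathcal E_1$.

Thus $\int|\phi|^2\vartheta_\Phi$ equals the left side of the lemma. It is finite, because $\mathcal E_1$ converges, and $\phi_Q$ is cuspidal on $G'$ and square integrable on $[G'']^1$.

Now replace $\Phi$ by $\Phi^\epsilon(v)=\epsilon^n\Phi(z_\epsilon v)$. This leaves $\mathcal E_1$ unchanged. By Poisson summation, $\vartheta_{\Phi^\epsilon}(g)\to\hat\Phi(0)$ as $\epsilon\to0$, for each $g\in G(\mathbb A)^1$.

It remains to dominate. Let $\mathcal B$ be a compact neighbourhood of $0$ in $\mathbb A^n$, and choose a Schwartz function $\Phi^0\ge1_{\mathcal B-\mathcal B}$. Any translate of $\mathcal B$ contains at most $1+\vartheta_{\Phi^0}(g)$ points of $Vg$. For $0<\epsilon\le1$, the function $\Phi^\epsilon$ is majorized by a combination of indicator functions of such translates, with bounded sum of coefficients. Hence $\vartheta_{\Phi^\epsilon}\ll1+\vartheta_{\Phi^0}$. We have just shown that this is integrable against $|\phi|^2$, so dominated convergence proves the lemma. ∎

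### 5.5. The residue

By (5.2), the residue at $s=1$ is $\operatorname{tr}(T\,\mathcal I(\rho,f))$, where $T=\mathsf E_1M^*(w)$. The operator $T$ is not an intertwining operator, and $\mathcal I(\rho)$ has many constituents. We show that only the Speh quotient contributes.

Let $\mathcal I_j$ be the kernel of $M^*(\tau_j)$ on $\mathcal I(\rho)$. These are submodules, and
$$0=\mathcal I_1\subset\mathcal I_2\subset\dots\subset\mathcal I_d=\ker\mathcal R,$$
where the last equality follows from (5.3).

Let $j<d$. By induction in stages through $Q$, the operator $M^*(\tau_j)$ acts only on the $G''$-variable. On that variable $\mathsf E_1$ is just the twist by $|\cdot|$. So the two operators commute, and
$$M^*(\tau_j)\,T=\mathsf E_1M^*(\tau_j)M^*(w)=\mathsf E_1M^*(\tau_jw).$$
The second equality holds because the lengths of $\tau_j$ and $w$ add.

The permutation $\tau_jw$ inverts every pair among the last $j+1$ factors. Hence $\tau_jw=\tau'\tau_{j+1}$ with lengths adding, and $M^*(\tau_jw)$ kills $\mathcal I_{j+1}$. We conclude that
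$$T\,\mathcal I_{j+1}\subset\mathcal I_j .$$
So the finite rank operator $T\,\mathcal I(\rho,f)$ preserves $\ker\mathcal R$ and is nilpotent on it. Its trace may therefore be computed on the quotient $\mathrm{Speh}(\sigma,d)$.

To find $T$ on the quotient, use (5.3) and $\tau_d=\tau_{d-1}w$:
$$(\mathcal RT\varphi,\mathcal R\varphi')=\big\langle\mathcal E_1\,M^*(w)\varphi,\ M^*(\tau_{d-1})M^*(w)\varphi'\big\rangle .$$
Apply (5.3) for $G''$, and then (5.4). The right side becomes the left side of Lemma 7 for $\phi=\mathcal R\varphi$ and $\phi'=\mathcal R\varphi'$. So $T$ acts on $\mathrm{Speh}(\sigma,d)$ as the scalar $\hat\Phi(0)$. This proves Theorem C. ∎

**Example.** Let $F=\mathbb Q$, let $f$ be spherical with spherical transform $\hat f$, and let $\Phi$ be the standard self-dual function. Let $\Lambda$ be the completed zeta function. Then (5.2) gives
$$Z_{(n)}(f,s)=\Lambda(ns)\prod_{j=1}^{n-1}\frac{\Lambda(js)}{\Lambda(js+1)}\;\hat f(s\rho).$$
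The residue at $s=1$ telescopes to $\hat f(\rho)$, the trace of the trivial representation. The quotient of zeta functions is the one in [Ya]. For $n=3$, its finite part is $\zeta(s)$ times the one in [DE].

## 6. Proof of Corollary D

Take $m=n$ and $d=1$ in $\mathcal E_s$. Let $K_{\rm ell}(g,g)$ be the sum of $f(g^{-1}\gamma g)$ over the $\gamma$ with irreducible characteristic polynomial. It has compact support on $[G]^1$, and its integral is $I_{\rm ell}(f)$. All these $\gamma$ lie in $X_1$, so unfolding gives
$$\Theta_{\rm ell}(f,s)=\int_{[G]^1}K_{\rm ell}(g,g)\,\mathcal E_s(g)\,dg .$$
The functional equation $\mathcal E_s(g,\Phi)=\mathcal E_{1-s}({}^tg^{-1},\hat\Phi)$ of [JS, §4] gives
$$\Theta_{\rm ell}(f,\Phi,s)=\Theta_{\rm ell}({}^tf,\hat\Phi,1-s).$$
So $\Theta_{\rm ell}^\natural(f)$ is the sum of the residues of $q(s)\Theta_{\rm ell}(f,s)$ between the lines $\operatorname{Re}s=1-c$ and $\operatorname{Re}s=c$. Since $q(0)=0$ and $q(1)=1$, this sum is $I_{\rm ell}(f)$.

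The same argument with the cuspidal kernel gives $\sum_\pi Z_{1,\pi}^\natural(f)=I_{\rm cusp}(f)$. All terms of Theorem A are bounded on $\operatorname{Re}s=c$ by Lemma 1, so applying $\natural$ gives (1.1). If a local component of $f$ has regular elliptic support, then $\Theta_{\rm red}$ vanishes termwise and $\Sigma$ vanishes by Lemma 2.

For statement 1, move the contour to $\operatorname{Re}s=\varepsilon$, using Theorem C. The zeros of $q$ cancel every pole except that of $q(s)Z_{d,\sigma}(f,\Phi,s)$ at $s=1$. Its residue is $\operatorname{tr}\mathrm{Speh}(\sigma,d)(f)$, and these traces sum to $I_{\rm res}(f)$.

For statement 2, note that ${}^th=h$ for spherical $h$. By Theorem B, the functional $h\mapsto Z^\natural_{(1^n)}(f*h)$ is integration of $\hat h$ against a finite measure on $\mathcal A_{(1^n)}$. By the preceding computation, its cuspidal part is $\sum_\pi\operatorname{tr}\pi(f)\,\hat h(\pi)$. The Dirichlet series $L^S(z,\pi,r)$ converges absolutely and uniformly in unitary $\pi$ for $\operatorname{Re}z$ large. For tempered $\pi$ it does so for $\operatorname{Re}z>1$. Fubini's theorem completes the proof. ∎

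## References

* [Al] S. A. Altuğ, *Beyond endoscopy via the trace formula: 1. Poisson summation and isolation of special representations*, Compos. Math. 151 (2015).
* [Ar80] J. Arthur, *A trace formula for reductive groups II*, Compos. Math. 40 (1980).
* [Ar17] J. Arthur, *Problems beyond endoscopy*, Progr. Math. 323 (2017).
* [Ar18] J. Arthur, *A stratification related to characteristic polynomials*, Adv. Math. 327 (2018).
* [Br] P. Brunovský, *A classification of linear controllable systems*, Kybernetika 6 (1970).
* [Ch] Y. Cheng, *Beyond endoscopy for GL₂ over ℚ with ramification 1: Poisson summation*, arXiv:2505.18967.
* [DE] T. Deng and M. Espinosa, *Beyond Endoscopy for GL(3,ℚ): Isolation of the residual spectrum via Poisson summation*, arXiv:2603.21506.
* [EEKW] M. Emory, M. Espinosa Lara, D. Kundu and T. A. Wong, *Beyond endoscopy via Poisson summation for GL(2,K)*, preprint.
* [FLN] E. Frenkel, R. Langlands and B. C. Ngô, *Formule des traces et fonctorialité: le début d'un programme*, Ann. Sci. Math. Québec 34 (2010).
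* [GKM] O. González, C. H. Kwan, S. J. Miller, R. Van Peski and T. A. Wong, *On smoothing singularities of elliptic orbital integrals on GL(n) and Beyond Endoscopy*, arXiv:1608.05938.
* [JS] H. Jacquet and J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).
* [JZ] H. Jacquet and D. Zagier, *Eisenstein series and the Selberg trace formula II*, Trans. Amer. Math. Soc. 300 (1987).
* [MW89] C. Mœglin and J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. École Norm. Sup. 22 (1989).
* [MW95] C. Mœglin and J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge University Press, 1995.
* [Sa] Y. Sakellaridis, *Transfer operators and Hankel transforms between relative trace formulas, I*, arXiv:1804.02383.
* [Wa] P. P. Warade, *Jacquet–Zagier treatment of the beyond endoscopy trace formula for GL₂*, arXiv:2609.01990.
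* [Wo] T. A. Wong, *A weighted invariant trace formula*, arXiv:2105.08754.
* [Ya] L. Yang, *A coarse Jacquet–Zagier trace formula for GL(n) with applications*, arXiv:2003.03450.
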